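\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{A Family of Airy Sheets between the Dyson Brownian Motion\\ and the Directed Landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Airy process is the limit both of the largest eigenvalue of Hermitian Brownian motion and of last passage percolation. When the starting point varies too, the two models give different random fields. We join these by a continuous curve of distinct fields, each of which has the joint probabilities of the Airy process along every monotone path. They are the edge limits of the Bougerol--Jeulin curvature deformation of Hermitian Brownian motion. We also prove that this deformation converges to the directed landscape if and only if its curvature diverges on the edge scale.
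\end{abstract}

\section{Introduction}

The Airy process has two origins. It governs the largest particle of the Dyson Brownian motion, and it governs the height of curved interfaces in the Kardar--Parisi--Zhang (KPZ) class \cite{PS}. Its joint probabilities are Fredholm determinants. They satisfy PDEs, found by Adler and van Moerbeke \cite{AvM} for two times and by Wang \cite{Wang} for any number of times. These equations were derived from a chain of random matrices, and they answered a question posed about a growth model.

How far does the agreement between the two subjects go? The surveys \cite{Fer,FS} stress that it is only partial. Each side now has a limit object with more parameters. For growth it is the Airy sheet, together with the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. For matrices, Sodin \cite{Sodin} constructed a two-parameter edge limit whose joint laws depend only on $\ell^1$ distances. The Airy process is a one-dimensional section of both.

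At finite size there is a bridge between the two sides. Bougerol and Jeulin \cite{BJ} found a Brownian motion on triangular matrices whose logarithmic singular values form a Dyson Brownian motion for every value of a parameter. Chapon and Chhaibi \cite{CC} interpreted this parameter, in rank one, as a curvature. Zero curvature gives Hermitian Brownian motion, and infinite curvature gives Brownian last passage percolation. The Dyson Brownian motion does not see the curvature, so neither do its determinants and PDEs.

In this paper we determine the two-parameter edge limit of this model in every regime of the curvature. Below a critical scale the limit is the random matrix field. Above it the limit is the Airy sheet, and the whole model converges to the directed landscape. On the critical scale we obtain a one-parameter family of fields that joins the two and, to our knowledge, is new. This transition differs from the known one for unitarily invariant matrix products \cite{LWW,Ahn}, in which the one-point law changes. Here the one-point law is the Tracy--Widom law throughout.

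We first describe the model and state the results. Section \ref{sec:finite} expresses the finite model through one Dyson Brownian motion and a flow of eigenvectors, and collects the estimates we need. Section \ref{sec:limit} takes the limit in each of the three regimes.

\subsection{Description of the model}

A Hermitian Brownian motion $H$ is normalized by $dH_{jk}\,dH_{lm}=\delta_{jm}\delta_{kl}\,dt$ and $H(0)=0$. In size $n$ its eigenvalues $\lambda_1>\dots>\lambda_n$ form the Dyson Brownian motion
\[
d\lambda_k=dB_k+\beta_k\,dt,\qquad \beta_k=\sum_{l\ne k}\frac1{\lambda_k-\lambda_l}.
\]
The spacing at the edge is of order one near the time $\tau=n^{1/3}$. Put
\begin{equation}\label{eq:center}
c(v)=2\tau^2+v\tau,\qquad A_k(v)=\lambda_k(\tau+v)-c(v).
\end{equation}
By \cite{CH}, the curves $A_k$ converge jointly in law, locally uniformly, to $A^\infty_k(v)=\cA_k(v/2)$. Here $\cA_1>\cA_2>\cdots$ is the parabolic Airy line ensemble. The ensemble $\cA(y)+y^2$ is stationary, its top curve is the Airy process, and $\cA_k\to-\infty$ locally uniformly as $k\to\infty$.

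Now let $H(t)$, $t\in\mathbb R$, be a Hermitian Brownian motion with indices in $\mathbb Z$. Let $Z$ be the lower triangular matrix with real diagonal such that $Z+Z^*=2H$. For a finite interval $I\subset\mathbb Z$ and $\kappa>0$, let $G^I(s,t)$ solve the Stratonovich equation
\begin{equation}\label{eq:model}
d_tG^I(s,t)=\kappa\circ dZ^I(t)\,G^I(s,t),\qquad G^I(s,s)=1,
\end{equation}
where $Z^I$ is the $I\times I$ block. Write the singular values of $G^I(s,t)$ as $e^{\kappa\Lambda^I_1(s,t)}\ge e^{\kappa\Lambda^I_2(s,t)}\ge\cdots$. For $\kappa=0$ let $\Lambda^I(s,t)$ be the spectrum of $H^I(t)-H^I(s)$, which is the limit as $\kappa\to0$. We omit $I$ when $I=\{1,\dots,n\}$. The fields that we study are
\begin{align}
S_n^\kappa(x,y)&=\Lambda_1(2x,\tau+2y)-2\tau^2-2(y-x)\tau,\\
L_n^\kappa(x,s;y,t)&=\Lambda_1^{(ns,nt]}(\tau s+2x,\tau t+2y)-2(t-s)\tau^2-2(y-x)\tau .
\end{align}

The Airy sheet $\cS$ of \cite{DOV} is a random continuous function on $\mathbb R^2$. Its law is invariant under diagonal shifts, and $\cS(x,y)$ has the law of $\cA_1(y-x)$. We use the following description of it, due to Dauvergne and Syed \cite[Theorem 1.1]{DS}. Let
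\[
d_k(y)=\min\sum_{j=1}^{k-1}\bigl(\cA_j(t_j)-\cA_{j+1}(t_j)\bigr),
\]
where the minimum is over monotone sequences $0,t_{k-1},\dots,t_1,y$. Thus $\cA_1(y)-\cA_k(0)-d_k(y)$ is the last passage value from $(0,k)$ to $(y,1)$. Then $\cS$ and $\cA$ can be coupled so that
\begin{equation}\label{eq:DS}
\cS(x,y)=\max_{k\ge1}\bigl(\cA_1(y)-d_k(y)+\cA_1(-x)-d_k(-x)-\cA_k(0)\bigr),\qquad x,y\ge0 .
\end{equation}
The directed landscape $\cL$ is determined by three properties \cite{DOV}. The sheet $\cL(\cdot,s;\cdot,s+a^3)$ has the law of $a\cS(\cdot/a^2,\cdot/a^2)$. Sheets over disjoint time intervals are independent. Finally,
\begin{equation}\label{eq:comp}
\cL(x,s;y,t')=\max_z\bigl(\cL(x,s;z,t)+\cL(z,t;y,t')\bigr),\qquad s<t<t'.
\end{equation}

We need one more object. Take finitely many strictly ordered continuous curves $A_k$ and an independent two-sided Hermitian Brownian motion $W$. Their \emph{eigenvector flow} is the unitary flow
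\begin{equation}\label{eq:flow}
\begin{gathered}
d_vT(v,v')=\circ\, d\Omega(v)\,T(v,v'),\qquad T(v',v')=1,\qquad T(v',v)=T(v,v')^{-1},\\
d\Omega_{kl}=\sigma_{kl}\,dW_{kl},\qquad \sigma_{kl}=\frac{\kappa}{\sinh\kappa(A_k-A_l)}\quad(k\ne l),\qquad\sigma_{kk}=0 .
\end{gathered}
\end{equation}
Regarding $A(v)$ as a diagonal matrix, we set
\begin{equation}\label{eq:E}
E(v)=e^{\kappa A(v)}\,T(v,0)\,e^{-\kappa A(0)/2}.
\end{equation}

\subsection{Statement of main results}

\begin{thm}[The family of sheets]\label{thm:family}
There are random continuous functions $\cS_\kappa$ on $\mathbb R^2$, $\kappa\in[0,\infty]$, such that $S_n^{\kappa_n}\to\cS_\kappa$ in law, locally uniformly, whenever $\kappa_n\to\kappa$. They have the following properties.
\begin{enumerate}
\item[(a)] $\cS_0$ is the edge limit of Hermitian Brownian motion, and $\cS_\infty$ is the Airy sheet.
\item[(b)] The law of $\cS_\kappa$ is invariant under diagonal shifts. If $x_0\ge\dots\ge x_m$ and $y_0\le\dots\le y_m$, then $(\cS_\kappa(x_j,y_j))_j$ has the law of $(\cA_1(y_j-x_j))_j$.
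\item[(c)] The map from $\kappa\in[0,\infty]$ to the law of $\cS_\kappa$ is continuous and injective. For $x>0$ the process $y\mapsto\cS_\kappa(x,y)-\cS_\kappa(0,y)$ is a semimartingale on $[0,1]$, and its quadratic variation $\mathcal V_x$ on this interval satisfies
\begin{equation}\label{eq:gamma}
\lim_{x\downarrow0}\frac{\EE\,\mathcal V_x}{8x}=\gamma(\kappa):=\EE\sum_{l\ge2}\frac{\kappa^2}{\sinh^2\kappa(\cA_1(0)-\cA_l(0))}.
\end{equation}
The function $\gamma$ decreases strictly from $\gamma(0)=\EE\sum_{l\ge2}(\cA_1(0)-\cA_l(0))^{-2}<\infty$ to $\gamma(\infty)=0$.
\end{enumerate}
\end{thm}

By (b), the determinant formulas and the PDEs of \cite{PS,AvM,Wang} hold for every $\cS_\kappa(x,y)+(x-y)^2$ along these monotone paths. The intermediate fields have an explicit description.

\begin{thm}[The critical sheets]\label{thm:critical}
Let $0<\kappa<\infty$, and let $T^K$ be the eigenvector flow of $A^\infty_1,\dots,A^\infty_K$, with the same $W$ for all $K$. For each $v$, the entries of $T^K(v,0)$ converge in probability as $K\to\infty$. The operator $E(v)$ on $\ell^2(\mathbb N)$ formed from the limit by \eqref{eq:E} is almost surely Hilbert--Schmidt. In the sense of finite-dimensional distributions,
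\begin{equation}\label{eq:critical}
\cS_\kappa(x,y)=\frac1\kappa\log\bigl\|E(2y)E(-2x)^*\bigr\|,\qquad x,y\ge0 .
\end{equation}
\end{thm}

Formula \eqref{eq:critical} is a finite curvature counterpart of \eqref{eq:DS}. Together with diagonal stationarity, it determines the law of $\cS_\kappa$.

We say that $L_n^{\kappa_n}$ converges to $\cL$ if, for any finitely many pairs $s<t$, the sheets $L_n^{\kappa_n}(\cdot,s;\cdot,t)$ converge jointly in law, locally uniformly, to those of $\cL$.

\begin{thm}[The directed landscape]\label{thm:landscape}
$L_n^{\kappa_n}$ converges to the directed landscape if and only if $\kappa_n\to\infty$.
\end{thm}

\begin{remark}
By Brownian scaling, the field $\Lambda(a^2s,a^2t)$ with parameter $\kappa$ has the law of $a\Lambda(s,t)$ with parameter $a\kappa$. So if \eqref{eq:model} is run with parameter $r$ for a time $n$, as is usual in last passage percolation, then $\kappa=rn^{1/3}$. The transition takes place at $r\asymp n^{-1/3}$, and every fixed $r>0$ gives the directed landscape.
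\end{remark}

\subsection{Notational convenience}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The times $u=2x$ and $v=2y$ range over a fixed compact set, and $n$ is large. Constants $C$ may depend on this set but not on $n$. The symbol $O_*(\varepsilon)$ denotes a random variable whose $L^p$ norm is at most $C_p\varepsilon$ for every $p<\infty$, uniformly in $n$ and in the times involved. We often write $\kappa$ for $\kappa_n$. We also put
\[
Y_l=A_1-A_l,\qquad h_l=\kappa Y_l,\qquad r_k=\sum_l\sigma_{kl}^2,\qquad \psi(z)=\kappa\coth\kappa z-\frac1z .
\]
The function $\psi$ is odd, smooth and increasing on $\mathbb R$. For a Hermitian matrix $M$ with eigenvalues $a_l$, let $\Psi_M(z)=\sum_l\psi(z-a_l)$, and let $\Psi(M)$ be the matrix $\Psi_M(M)$.

\section{The two-parameter field in the Dyson Brownian motion}\label{sec:finite}

\subsection{Reduction to eigenvalues and eigenvectors}

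Let $\kappa>0$. It is convenient to replace \eqref{eq:model} by a unitarily invariant model. Let $H$ be an $n\times n$ Hermitian Brownian motion under $\QQ$, and let
\[
d_tg(s,t)=\kappa\circ dH(t)\,g(s,t),\qquad g(s,s)=1.
\]
Write the singular values of $g(s,t)$ as $e^{\kappa\ell_k(s,t)}$, in decreasing order. Put $\rho=\diag(n+1-2j)_{j\le n}$ and
\[
\varphi(\lambda)=\prod_{k<l}\frac{\kappa(\lambda_k-\lambda_l)}{\sinh\kappa(\lambda_k-\lambda_l)} .
\]
The next lemma is the argument of \cite{BJ}, applied to all pairs of times.

\begin{lemma}\label{lem:measure}
The densities $e^{\kappa^2t\Tr\rho^2/2}\varphi(\ell(0,t))$ define a measure $\PP$ on the filtration of $H$. Under $\PP$, the field $(\ell(s,t))_{0\le s\le t}$ has the law of $(\Lambda(s,t))_{0\le s\le t}$.
\end{lemma}

\begin{proof}
Let $X_t=G(0,t)^*G(0,t)$. The squared singular values of $G(s,t)$ are the eigenvalues of $X_s^{-1}X_t$. They do not change if the whole path $X$ is conjugated by a unitary matrix. It\^o's formula gives
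\[
d(G^*G)=2\kappa\,G^*(dH+\kappa\rho\,dt+\kappa n\,dt)\,G,\qquad d(g^*g)=2\kappa\,g^*(dH+\kappa n\,dt)\,g .
\]
The second equation defines a diffusion on positive matrices whose law is conjugation invariant and does not depend on the choice of square root $g$. By Girsanov's theorem, the law of $X$ on $[0,t]$ has density $e^{\kappa^2t\Tr\rho^2/2}\prod_jG_{jj}(0,t)^{\rho_j}$ with respect to it. This density is a function of $X_t$, since $G(0,t)$ is the Cholesky factor of $X_t$.

For invariant functionals we may average the density over unitary conjugations of $X_t$. By the formula for spherical functions of complex groups \cite[Ch.~IV, Theorem 5.7]{Hel}, the average of $\prod_jG_{jj}^{\rho_j}$ is $\varphi$. The averaged density is again a martingale.
\end{proof}

From now on we work under $\PP$. Write $g(0,t)^*g(0,t)=V^*e^{2\kappa\lambda}V$ with $V$ unitary. The usual perturbation formulas (as in \cite{NRW}) give, under $\QQ$ and for a suitable choice of phases,
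\begin{equation}\label{eq:skew}
d\lambda_k=dB_k+C_k\,dt,\qquad C_k=\sum_{l\ne k}\kappa\coth\kappa(\lambda_k-\lambda_l),\qquad dV=\circ\,d\Omega\,V .
\end{equation}
Here $\Omega$ is as in \eqref{eq:flow}, and $W$ is independent of $B$. We have $\partial_k\log\varphi=\beta_k-C_k=-\Psi_\lambda(\lambda_k)$. So under $\PP$ the process $\lambda$ is the Dyson Brownian motion, and the increments of $V$ form its eigenvector flow.

For any $t_0$, the \emph{reversed flow} $\tilde g(s,t)=g(t_0-t,t_0-s)^*$ has the law of $g$ on $[0,t_0]$. This is clear under $\QQ$, and reversal preserves the density.

\begin{lemma}\label{lem:rep}
(a) For nested intervals $[s_0,t_0]\subset\dots\subset[s_m,t_m]$, the vector $(\Lambda(s_j,t_j))_j$ has the law of $(\lambda(t_j-s_j))_j$.

(b) Let $E$ be formed by \eqref{eq:E} from the curves \eqref{eq:center} and their eigenvector flow. Jointly in $0\le x\le\tau/4$ and $y\ge0$, the field $S_n^\kappa(x,y)$ has the law of $\kappa^{-1}\log\|E(2y)E(-2x)^*\|$.
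\end{lemma}

\begin{proof}
(a) We may assume $s_m=0$. Under $\QQ$, extending an interval at either end multiplies $g$ by an independent, conjugation invariant increment. Taking adjoints shows that both kinds of extension move the singular values by the diffusion \eqref{eq:skew}. Weighting by the density at the last interval turns this diffusion into the Dyson Brownian motion.

(b) Apply \eqref{eq:skew} to the flow reversed from time $\tau$. This gives a Dyson Brownian motion $\lambda$ up to time $\tau$, with eigenvector matrix $\tilde V$, such that $g(u,\tau)=\tilde V(\tau-u)^*e^{\kappa\lambda(\tau-u)}$ up to a unitary factor on the right. Define $V(\tau)$ by $g(0,\tau)=\tilde V(\tau)^*e^{\kappa\lambda(\tau)}V(\tau)$. Continue $(\lambda,V)$ after time $\tau$ using the forward flow, whose noise is independent of the past. Then $g(u,\tau+v)=g(0,\tau+v)g(0,\tau)^{-1}g(u,\tau)$ equals, up to unitary factors on both sides,
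\[
e^{\kappa\lambda(\tau+v)}\,V(\tau+v)V(\tau)^{-1}\,e^{-\kappa\lambda(\tau)}\,\tilde V(\tau)\tilde V(\tau-u)^{-1}\,e^{\kappa\lambda(\tau-u)} .
\]
The two unitary increments are $T(v,0)$ and $T(0,-u)$. Finally, $c(v)-c(0)+c(-u)=c(v-u)$.
\end{proof}

Part (a) also holds for $\kappa=0$, by independence of increments.

We shall also follow two starting times at once. Let $U(v)$ be the unitary factor in the polar decomposition $g(0,\tau+v)=U|g(0,\tau+v)|$, and set
\[
M_u(v)=\frac1{2\kappa}\log\bigl(U^*g(u,\tau+v)g(u,\tau+v)^*U\bigr)-c(v-u),\qquad \Pi=\Psi(M_u)-\Psi(M_0).
\]
The spectrum of $M_u(v)$, as a process in $v$, has the law of $A(v-u)$. We write $a_l,e_l$ for the eigenvalues and unit eigenvectors of $M_0$. Primes denote the corresponding quantities for $M_u$.

\begin{lemma}\label{lem:pair}
(a) The process given by $d\hat H=U^*dH\,U+\Psi(M_0)\,dv$ is a Hermitian Brownian motion in the filtration of $H$, and
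\begin{equation}\label{eq:aprime}
da'_l=\langle e_l',d\hat H\,e_l'\rangle+\bigl(\beta_l'-\tau+\langle e_l',\Pi e_l'\rangle\bigr)\,dv .
\end{equation}

(b) For fixed $v$, up to a simultaneous unitary conjugation, $(M_u(v),M_0(v))$ has the law of $(A(v-u),T^*A(v)T)$ with $T=T(v,v-u)$.

(c) The matrix $N(t)=T(t,t_0)^*\Psi(A(t))T(t,t_0)$, $t\ge t_0$, is a martingale.
\end{lemma}

\begin{proof}
Under $\QQ$, the martingale part of $d\log\varphi(\ell(0,\tau+v))$ is $-\Tr(\Psi(M_0)U^*dH\,U)$. Also $da_l'=\langle e'_l,U^*dH\,Ue'_l\rangle+(C_l'-\tau)dv$. Girsanov's theorem gives (a). Part (b) is \eqref{eq:skew} for the flow reversed from time $\tau+v$.

For (c), put $\psi_j=\Psi_A(A_j)=-\partial_j\log\varphi$. By It\^o's formula, $T\,dN\,T^*$ is the sum of $\diag(d\psi_j)$, the It\^o differential $((\psi_j-\psi_l)\sigma_{jl}dW_{jl})_{j,l}$, and $\diag(\sum_l\sigma_{jl}^2(\psi_l-\psi_j))dt$. The martingale property in Lemma \ref{lem:measure} says that
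\[
\tfrac12\Delta\log\varphi+\tfrac12|\nabla\log\varphi|^2+\sum_lC_l\,\partial_l\log\varphi
\]
is constant. Apply $\partial_j$, using $\partial_jC_l=\sigma_{jl}^2$ for $l\ne j$ and $\partial_jC_j=-r_j$. We get
\[
\tfrac12\Delta\psi_j+\sum_l\beta_l\,\partial_l\psi_j+\sum_l\sigma_{jl}^2(\psi_l-\psi_j)=0 .
\]
Thus $N$ has no drift. It is bounded for fixed $n$, so it is a martingale.
\end{proof}

\subsection{Estimates for the eigenvalues}

Let $N_j=\#\{l:j\le Y_l<j+1\}$ and $\omega=\sup_{j\ge0}N_j(1+j)^{-2/3}\ge1$. For bounded $\kappa$ we have
\begin{equation}\label{eq:count}
\#\{l:j\le h_l<j+1\}\le C\omega\,\kappa^{-5/3}(1+j)^{2/3}.
\end{equation}

\begin{lemma}\label{lem:GUE}
The centered Dyson Brownian motion satisfies the following bounds.
\begin{enumerate}
\item[(i)] $A_1$, $e^{A_1}$, $N_j(1+j)^{-1/2}$ and $\omega$ are $O_*(1)$, uniformly in $j$.
\item[(ii)] $\EE Y_2^{-p}\le C_p$ for $0<p<3$, and $\EE(\beta_1-\tau)^2\le C$.
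\item[(iii)] $A_1(v)-A_1(v')=O_*(|v-v'|^{1/2})$.
\item[(iv)] Let $\Xi=\sum_{l\ge2}\xi(Y_l)$. If $|\xi'(a)|\le a^{-2}$, then $\EE|\Xi(v)-\Xi(v')|\le C$. If $|\xi'(a)|\le(1+a)^{-2}$, then $\Xi(v)-\Xi(v')=O_*(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bounds on $A_1$ follow from the tail estimates of \cite{LR} and Gaussian concentration. The uniform bounds for Hermite functions \cite{AW} give $\nu(a)\le C(1+|a|)^{1/2}$ for the one-point function $\nu$ of $A(v)$. The number of points in a fixed interval is distributed as a sum of independent Bernoulli variables, so its $L^p$ norm is at most $C_p(1+\text{its mean})$. Splitting according to $\lfloor A_1\rfloor$ and using the Cauchy--Schwarz inequality gives the bound on $N_j$. Then $\EE\omega^p\le C_p\sum_j(1+j)^{-p/6}$, which is finite for $p>6$.

(ii) Let $\Phi(a)$ be the vector of the first $n$ Hermite functions, orthonormal in the variable $a$. Then $\nu=|\Phi|^2$, and the two-point function is $|\Phi(a)\wedge\Phi(b)|^2\le\nu(a)|\Phi(a)-\Phi(b)|^2$. The Hermite equation gives $|\Phi'|^2\le\nu''/2+C(1+|a|)\nu$. Integrating against a bump function shows that $\int_j^{j+2}|\Phi'|^2\le C(1+|j|)^{3/2}$. Hence
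\[
\PP(Y_2<\varepsilon)\le\PP(|A_1|>L)+CL^3\varepsilon^3\qquad(L\ge1\ge\varepsilon).
\]
Taking $L$ to be a small power of $1/\varepsilon$ proves the first claim. Integration by parts in $\lambda_1$, at time $t=\tau+v$, gives
\[
\EE(2\beta_1-\lambda_1/t)^2=1/t+2\,\EE\sum_{l\ge2}Y_l^{-2}\le C.
\]
Since $\lambda_1/t=2\tau+O_*(1)$, the second claim follows.

(iii), (iv) We use the Gaussian rotation argument of Maurey and Pisier. For $t=\tau+v<t'=\tau+v'$, write $H(t')=bH_\theta$, where $b=\sqrt{t'/t}=1/\cos\theta$. Here $H_\theta=\cos\theta\,H(t)+\sin\theta\,H'$, and $H'$ is an independent copy of $H(t)$. The matrices $H_\theta$ and $\partial_\theta H_\theta$ are independent. So for a function $F$ of the spectrum,
\[
\|F(H_\theta)-F(H_0)\|_{L^p}\le C_p\,\theta\sqrt t\,\|\nabla F\|_{L^p},\qquad \theta\sqrt t\le C|v-v'|^{1/2}.
\]
For $F=\lambda_1$ we have $|\nabla F|=1$, and the dilation by $b$ contributes $(v'-v)(\tau+O_*(1))$. This gives (iii). For $F=\Xi$ we have $|\nabla F|\le2\sum|\xi'(Y_l)|$. The dilation contributes at most $C\tau^{-1}\sum_{l\ge2} Y_l^{-1}$ in the first case and $C\tau^{-1}\sum(1+Y_l)^{-1}$ in the second. Now
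\[
\sum_l(1+Y_l)^{-1}\le\sum_{j\le\tau^2}\frac{N_j}{1+j}+\frac n{\tau^2}=O_*(\tau),
\]
so (iv) follows from (i) and (ii).
\end{proof}

By Lemma \ref{lem:rep}(a), part (iii) bounds the increments of $S_n^\kappa$ in each variable. Kolmogorov's criterion shows that \emph{$S_n^{\kappa_n}$ is tight for every sequence $\kappa_n$}. The law of $S_n^\kappa$ is invariant under diagonal shifts. To identify a limit, it is therefore enough to find its finite-dimensional distributions for $x,y>0$. Every limit has property (b) of Theorem \ref{thm:family}.

\subsection{Estimates for the eigenvectors}

Given $A$, the flow $T$ has independent increments, and the law of each increment is invariant under conjugation by diagonal unitary matrices. A column $z$ of $T$ satisfies
\begin{equation}\label{eq:column}
dz_j=\sum_l\sigma_{jl}z_l\,dW_{jl}-\tfrac12r_jz_j\,dt .
\end{equation}
The same equation holds backwards in time, with a reversed noise. Hence $\EE(|T_{lk}(v,v')|^2\mid A)$ is the transition probability, from $k$ at time $v'$ to $l$ at time $v$, of the random walk with jump rates $\sigma_{jl}^2$. For $\kappa=0$ this is the one-particle eigenvector moment flow of Bourgade and Yau \cite{BY}.

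Let $k(t)$ be this walk, run forwards or backwards, and let $h=h_{k(t)}(t)$ be its depth. Let $\cG F$ denote the drift of $F(h)$ when $A$ and the walk are run together. The singularities of the jump rates and of the Dyson drift cancel, which gives the following bounds.

\begin{lemma}\label{lem:walk}
Let $\kappa$ be bounded, and put $\Upsilon=\omega^8+\omega^2Y_2^{-2}$, which is bounded in $L^{5/4}$. For $\varepsilon>0$, $1\le\theta\le3/2$ and large $n$,
\begin{align}
\cG h^2&\le C\kappa^{1/3}(h^2+\Upsilon),\label{eq:L1}\\
\cG e^{-\theta h}&\le(\varepsilon h+C_\varepsilon\omega^4)\,e^{-\theta h}.\label{eq:L2}
\end{align}
\end{lemma}

\begin{proof}
Forwards, the drift of $Y_k$ is $\beta_1-\beta_k$. Backwards, $H$ is a Brownian bridge to $0$, and there is an extra drift $-Y_k/(\tau+v)$. Put $\chi(h)=1/h-h/\sinh^2h$. Compensating the jumps gives
\[
\cG F=(b_0+b_1+b_2)F'(h)+\kappa^21_{k\ne1}F''(h)+\kappa^2\sum_{l\ne k}\frac{F(h_l)-F(h)-(h_l-h)F'(h)}{\sinh^2(h_l-h)},
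\]
where
\[
b_0=\kappa^2\sum_{l\ge2}\frac{h_l}{\sinh^2h_l},\qquad b_1=\kappa^2\sum_l\bigl(\chi(h_l)-\chi(h_l-h)\bigr),\qquad -Ch/\tau\le b_2\le0 .
\]
We have $|\chi(h)|\le C(1+|h|)^{-1}$ and $|\chi'(h)|\le C(1+|h|)^{-2}$. In $b_1$, use the first bound for $h_l\le2h+2$ and the second for the other terms. With \eqref{eq:count} and the definition of $\omega$, we obtain
\[
|b_1|\le C\kappa^{1/3}\omega(1+h)^{3/4},\qquad 0\le b_0\le C\kappa\sum_{l\ge2}\frac{e^{-h_l}}{Y_l}\le C\kappa^{1/3}\omega(1+Y_2^{-1}).
\]
For $F=h^2$, the jump term is at most $C\kappa^2\sum_le^{-|h_l-h|/2}\le C\kappa^{1/3}\omega(1+h)^{2/3}$. For $F=e^{-\theta h}$ it is at most $F(h)$ times this bound. We may drop $b_2$ in the first case and $b_0$ in the second, because of their signs. Young's inequality finishes the proof.
\end{proof}

\section{The two-parameter field in the Airy limit}\label{sec:limit}

In Subsections \ref{sec:crit} and \ref{sec:large} we use the representation in Lemma \ref{lem:rep}(b). We couple the curves $A$ for all $n$ so that they converge almost surely to $A^\infty$, and we use the same independent $W$ for all $n$.

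\subsection{Critical curvature}\label{sec:crit}

Suppose that $\kappa_n\to\kappa\in(0,\infty)$, and fix $v\ne0$. We show that $E(v)$ converges in probability in Hilbert--Schmidt norm. For $v=0$ this is immediate from Lemma \ref{lem:GUE}(i).

We first treat the entries. Let $z$ be the $k$th column of $T(v,0)$, and let $z^K$ be the same column for the flow of $A_1,\dots,A_K$. By \eqref{eq:column}, the numbers $q_j=\EE(\overline{z_j^K}z_j\mid A)$, $j\le K$, satisfy
\[
\dot q_j=\sum_{l\le K}\sigma_{jl}^2(q_l-q_j)-\tfrac12\sum_{l>K}\sigma_{jl}^2\,q_j .
\]
This is the walk on $\{1,\dots,K\}$, killed at half of its exit rate. Therefore
\[
\EE|z-z^K|^2=2-2\,\EE\sum_jq_j\le2\,\PP(\text{the walk from $k$ leaves $\{1,\dots,K\}$ between times $0$ and $v$}).
\]
By \eqref{eq:L1} and optional stopping, the maximal depth of the walk is tight in $n$. Moreover $\min_tY^\infty_{K+1}(t)\to\infty$. So the right side tends to $0$ as $n\to\infty$ and then $K\to\infty$. For fixed $K$ the coefficients of the equation for $z^K$ converge uniformly, so $z^K$ converges in $L^2$ to the $k$th column of $T^K(v,0)$. It follows that the columns of $T(v,0)$ as $n\to\infty$, and those of $T^K(v,0)$ as $K\to\infty$, converge in $L^2$ to the same limits.

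Next we treat the tail. Let $\theta$ increase linearly from $5/4$ to $3/2$ as time runs from $0$ to $v$. By \eqref{eq:L2} with $\varepsilon=1/(4|v|)$, the process $\exp(-\theta h-C\int\omega^4)$ is a supermartingale, where the integral is over the elapsed time. Thus
\[
\EE\Bigl(e^{-C\int\omega^4}\sum_l|T_{lk}(v,0)|^2e^{-3h_l(v)/2}\Bigm|A(0)\Bigr)\le e^{-5h_k(0)/4}.
\]
Multiply by $e^{9h_k(0)/8}$ and sum over $k$. Since $\sum_ke^{-h_k/8}\le C\omega$ and $\int\omega^4$ is tight, the sum
\[
\Sigma=\sum_{k,l}|T_{lk}(v,0)|^2e^{-3h_l(v)/2+9h_k(0)/8}
\]
is tight. On the other hand, \eqref{eq:E} gives
\[
\sum_{\max(k,l)>K}|E_{lk}(v)|^2\le e^{2\kappa A_1(v)-\kappa A_1(0)}\,\Sigma\,\max\bigl(e^{-h_{K+1}(v)/2},e^{-h_{K+1}(0)/8}\bigr).
\]
This tends to $0$ in probability as $n\to\infty$ and then $K\to\infty$. Hence $E(v)$ converges in Hilbert--Schmidt norm. By Lemma \ref{lem:rep}(b) and tightness, $S_n^{\kappa_n}$ converges to a field $\cS_\kappa$ satisfying \eqref{eq:critical}. This proves Theorem \ref{thm:critical}.

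\subsection{Large curvature}\label{sec:large}

Suppose that $\kappa_n\to\infty$. Since the one-point laws are known, a lower bound will suffice. Write $\zeta_n\succeq a$ if $\PP(\kappa^{-1}\log|\zeta_n|<a-\varepsilon)\to0$ for all $\varepsilon>0$. Here $a$ may depend on $A^\infty$.

Fix $k$, and let $\eta=\sum_{j\le k}\int r_j\,dt$, the integral being over our compact time interval. Let $\delta$ be the smallest gap among the top $k+1$ curves on this interval. Then
\[
r_j\le\Bigl(\frac{\kappa\delta}{\sinh\kappa\delta}\Bigr)^2\sum_{l\ne j}(A_j-A_l)^{-2},\qquad j\le k.
\]
The gap $\delta$ has a positive limit, and the time integral of the sum is tight by Lemma \ref{lem:GUE}(i). So $\eta\to0$ in probability.

\emph{One step.} Fix $t<t'$ and condition on $A$. By \eqref{eq:column}, $\EE T_{jj}(t',t)=\exp(-\frac12\int_t^{t'}r_j)$. So each of the first $k$ columns of $T(t',t)$ has mean square distance at most $\eta$ from its initial value. In particular $T_{11}(t',t)\succeq0$.

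Let $j<k$, let $z$ be column $j+1$ of $T(\cdot,t)$, and put $J=\int_t^{t'}\sigma_{j,j+1}^2$. The walk enters $\{1,\dots,j\}$ at rate at most $j\sigma_{j,j+1}^2$, so $\sum_{l\le j}\EE|z_l|^2\le jJ$. Insert these two bounds into \eqref{eq:column}, and use $|\sigma_{jl}|\le\sigma_{j,j+1}$ for $l>j$. We get
\[
\EE\Bigl|T_{j,j+1}(t',t)-\int_t^{t'}\sigma_{j,j+1}\,dW_{j,j+1}\Bigr|^2\le C_k(\eta+\eta^2)J .
\]
The integral is a complex Gaussian variable of variance $J$. Laplace's method for $J$ now gives
\begin{equation}\label{eq:onestep}
T_{j,j+1}(t',t)\succeq-\min_{[t,t']}\,(A_j^\infty-A_{j+1}^\infty).
\end{equation}

\emph{Products.} Let $T'$ and $T''$ be increments over adjacent intervals, and let $D$ be a diagonal matrix depending only on $A$. Conjugate $T'$ by an independent uniform phase $e^{\ii\vartheta}$ in coordinate $j$. This preserves the joint law of $(A,T',T'')$. It changes $|(T'DT'')_{ml}|$ into
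\[
|e^{\ii\vartheta}T'_{mj}D_{jj}T''_{jl}+b|,
\]
where $b$ does not depend on $\vartheta$. For $\alpha\ne0$, the probability that $|e^{\ii\vartheta}\alpha+b|<\varepsilon|\alpha|$ is at most $C\varepsilon$. Hence $T'_{mj}D_{jj}T''_{jl}\succeq a$ implies $(T'DT'')_{ml}\succeq a$.

Apply this rule and \eqref{eq:onestep} to partitions of $[0,2y]$ into $k-1$ intervals with rational interior endpoints. Taking the supremum over these partitions gives $T_{1k}(2y,0)\succeq-d_k(y)$. In the same way $T_{1k}(-2x,0)\succeq-d_k(-x)$. One more application, with $D=e^{-\kappa A(0)}$, gives
\[
\bigl(E(2y)E(-2x)^*\bigr)_{11}\succeq\cA_1(y)-d_k(y)-\cA_k(0)-d_k(-x)+\cA_1(-x).
\]
This holds for every $k$. By \eqref{eq:DS}, $S_n^{\kappa_n}(x,y)\ge\cS(x,y)-o(1)$ in probability, for all $x,y>0$.

Both $S_n^{\kappa_n}(x,y)$ and $\cS(x,y)$ have, in the limit, the law of $\cA_1(y-x)$. Thus $\arctan S_n^{\kappa_n}(x,y)-\arctan\cS(x,y)$ has mean tending to $0$, and its negative part tends to $0$ as well. So $S_n^{\kappa_n}(x,y)\to\cS(x,y)$ in probability, and $S_n^{\kappa_n}$ converges in law to the Airy sheet.

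\subsection{Small curvature}

Suppose that $0<\kappa=\kappa_n\le1$ and $\kappa_n\to0$. The matrices $g$ can still be very far from the identity, so we cannot expand them in $\kappa$. We compare resolvents instead. For a Hermitian matrix $M$ put
\[
R=(\ii-M)^{-1},\qquad m=\Tr R-\tau,\qquad\Theta(M)=(R,m),\qquad|\Theta|^2=\|R\|_2^2+|m|^2 .
\]
If $dM=d\hat H-\tau\,dv$, then It\^o's formula gives the closed system
\begin{equation}\label{eq:flat}
dR=R\,d\hat H\,R+mR^2\,dv,\qquad dm=\Tr(R^2\,d\hat H)+m\Tr R^2\,dv .
\end{equation}
The equation for $m$ is the familiar one for the Stieltjes transform, used at the edge in \cite{HZ}. The quadratic variation of $\int R_1\,d\hat H\,R_2$ in Hilbert--Schmidt norm is $\int\|R_1\|_2^2\|R_2\|_2^2\,dv$. So the coefficients of \eqref{eq:flat} are locally Lipschitz in $\Theta$, \emph{with constants independent of $n$}.

If $M$ has the spectrum $A(v)$, then $\|R\|_2=O_*(1)$ and $|m-(\beta_1-\tau)|\le O_*(1)(1+Y_2^{-1})$. By Lemma \ref{lem:GUE}(ii), $m$ is then bounded in $L^2$.

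\begin{lemma}\label{lem:flat}
Fix $u\ge0$ and $v_0\le v_1$. Let $\hat M$ be a Hermitian matrix, measurable at time $\tau+v_0$, whose spectrum has the law of $A(v_0-u)$. If $\Theta(\hat M)-\Theta(M_u(v_0))\to0$ in probability, then
\[
\Theta(M_u(v_1))-\Theta\bigl(\hat M+\hat H(v_1)-\hat H(v_0)-(v_1-v_0)\tau\bigr)\to0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an exact equation.} Let $(R,m)=\Theta(M_u)$, and define
\[
P=e^{\kappa M_0},\qquad f=\kappa\coth\kappa(\ii-M_u)-\kappa,\qquad F=f+2\kappa,\qquad\Gamma=PFP .
\]
We have $e^{2\kappa M_u}=PXP$, where $X=e^{2\kappa u\tau}(g(0,u)^*g(0,u))^{-1}$ does not depend on $v$. Since $F=2\kappa(1-e^{2\kappa(M_u-\ii)})^{-1}$, it follows that $\Gamma=2\kappa(P^{-2}-e^{-2\kappa\ii}X)^{-1}$. Also
\[
d(P^{-2})=-2\kappa P^{-1}\bigl(U^*dH\,U-(\kappa n+\tau)\,dv\bigr)P^{-1},\qquad \Tr F-\kappa n-\tau=m+\Psi_{M_u}(\ii).
\]
It\^o's formula for the inverse now gives
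\begin{equation}\label{eq:Gamma}
d\Gamma=PF\bigl(d\hat H+(m+Q)\,dv\bigr)FP,\qquad Q=\Psi_{M_u}(\ii)-\Psi(M_0).
\end{equation}

We record three elementary bounds. We have $|\sinh\kappa(\ii-a)|^2=\sinh^2\kappa a+\sin^2\kappa$. So the eigenvalues $f_l$ of $f$ satisfy
\begin{equation}\label{eq:f}
|f_l|\le O_*(1)\frac{e^{-h_l'}}{1+Y_l'},\qquad\Bigl|f_l-\frac1{\ii-a_l'}\Bigr|\le O_*(1)\frac{\kappa}{1+h_l'},
\end{equation}
with factors $O_*(1)$ that do not depend on $l$. Next, $|\psi'(z)|\le C\kappa^2/(1+\kappa^2|z|^2)$ for $|\operatorname{Im}z|\le1$. So \eqref{eq:count} gives
\begin{equation}\label{eq:Psi}
|\Psi_A'(z)|\le C\kappa^{1/3}\omega\,(1+\kappa|z-A_1|)^{2/3},\qquad|\operatorname{Im}z|\le1 .
\end{equation}

\emph{Step 2: comparing the two eigenbases.} We claim that, at each time $v$,
\begin{equation}\label{eq:two}
\EE\|(P-1)f\|_2^2\le C\kappa^{1/3},\qquad\EE\|f\,\Pi f\|_2^2\le C\kappa^{2/3}.
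\end{equation}
Use Lemma \ref{lem:pair}(b), with $t_0=v-u$. Then $f$ is a diagonal matrix determined by $A(t_0)$. For $t_0\le t\le v$, put $\pi_j(t)=\sum_l|T_{jl}(t,t_0)|^2|f_l|^2$. The total mass of $\pi$ is $\|f\|_2^2=O_*(1)$. At time $t_0$, \eqref{eq:f} and \eqref{eq:count} give $\sum_j\pi_jh_j^2=O_*(\kappa^{1/3})$. By \eqref{eq:L1},
\[
\EE\sum_j\pi_j(t)h_j(t)^2\le C\kappa^{1/3},\qquad t_0\le t\le v .
\]
Now $\|(P-1)f\|_2^2=\sum_j\pi_j(v)(e^{\kappa A_j(v)}-1)^2$, and $|e^{\kappa A_j}-1|\le O_*(\kappa)+h_j$. This proves the first bound.

For the second, $f\,\Pi f=f(N(t_0)-N(v))f$ is a martingale increment by Lemma \ref{lem:pair}(c). From \eqref{eq:Psi} and the exponential decay of $1/\sinh$,
\[
|\sigma_{jl}(\psi_j-\psi_l)|\le C\kappa^{1/3}\omega(1+\min(h_j,h_l))^{2/3},\qquad|\nabla\psi_j|\le C\kappa^{1/3}\omega(1+h_j)^{2/3}.
\]
So the quadratic variation of $fNf$ grows at rate at most
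\[
\sum_{j,l}\sigma_{jl}^2(\psi_j-\psi_l)^2\pi_j\pi_l+\Bigl(\sum_j\pi_j|\nabla\psi_j|\Bigr)^2\le C\kappa^{2/3}\omega^2\Bigl(\sum_j\pi_j(1+h_j)^{2/3}\Bigr)^2.
\]
By H\"older's inequality, the last square is at most $\|f\|_2^{8/3}(\sum_j\pi_j(1+h_j)^2)^{2/3}$. A second use of H\"older's inequality bounds the expected rate by $C\kappa^{2/3}$. This proves \eqref{eq:two}.

\emph{Step 3: the errors vanish.} By \eqref{eq:count} and \eqref{eq:f}, $\|\kappa P\|_2$ and $\|f-R\|_2$ are $O_*(\kappa^{1/6})$. The quantity $\|(P-1)f\|_2=\|f(P-1)\|_2$ is $O_*(1)$ and tends to $0$ in $L^2$. Therefore
\begin{equation}\label{eq:close}
\|PF-R\|_2+\|FP-R\|_2+\|\Gamma-R\|_2\to0\quad\text{in every $L^p$, uniformly in $v$.}
\end{equation}

Next we bound $PFQFP$. The matrix $Q$ commutes with $P$. Lemma \ref{lem:GUE}(iv) gives $\Psi_{M_u}(a_1')-\Psi_{M_0}(a_1)=O_*(1)$. With \eqref{eq:Psi}, the eigenvalues of $Q$ then satisfy $|Q_j|\le O_*(1)\kappa^{-2/3}(1+h_j)^{5/3}$. Thus
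\[
\kappa^2\|PQP\|_2=O_*(\kappa^{1/2}),\qquad\kappa\|PQ\|=O_*(\kappa^{1/3}).
\]
Furthermore,
\[
fQf=f\bigl(\Psi_{M_u}(\ii)-\Psi(M_u)\bigr)f+f\,\Pi f.
\]
The first term has Hilbert--Schmidt norm $O_*(\kappa^{1/3})$, by \eqref{eq:f} and \eqref{eq:Psi}. The second is bounded in \eqref{eq:two}. Expanding $F=f+2\kappa$, we conclude that $\EE\|PFQFP\|_2\to0$, uniformly in $v$.

By \eqref{eq:aprime}, $m$ satisfies its equation in \eqref{eq:flat} up to the error
\[
\sum_l\int(\ii-a_l')^{-2}\langle e_l',\Pi e_l'\rangle\,dv .
\]
For fixed $l$ we have $f_l\cdot(\ii-a_l')\to1$ uniformly in time, in probability. So each single term tends to $0$ by \eqref{eq:two}.

For the tail, recall that $a'$ is a centered Dyson Brownian motion in its own filtration. By \eqref{eq:aprime}, its driving Brownian motions are $\int\langle e_l',d\hat He_l'\rangle+\int\langle e_l',\Pi e_l'\rangle dv$. The sum over $l>K$ is thus the difference of two martingales, one in the filtration of $a'$ and one in that of $H$. Each has quadratic variation $\int\sum_{l>K}|\ii-a_l'|^{-4}dv$. Since $l\le C\omega'(1+Y_l')^{5/3}$, its expectation tends to $0$ as $K\to\infty$, uniformly in $n$.

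\emph{Step 4: stability.} By \eqref{eq:Gamma}, Step 3, the $L^2$ bound on $m$ and Doob's inequality, $(\Gamma,m)$ satisfies the integrated form of \eqref{eq:flat} up to a continuous adapted error. This error tends to $0$ uniformly on $[v_0,v_1]$, in probability.

Let $\Theta^0=(R^0,m^0)$ be the exact solution started from $\Theta(\hat M)$. The spectrum of the underlying matrix is a centered Dyson Brownian motion. So \eqref{eq:flat} shows that $\sup_v|m^0|$ is bounded in $L^1$. As $\|R^0\|_2^2=|\operatorname{Im}m^0|$, the variable $\sup_v|\Theta^0|$ is tight.

Include the initial discrepancy in the error. Stop when $|\Theta^0|$ reaches $L$, or $|(\Gamma,m)-\Theta^0|$ reaches $1$, or the error reaches $\varepsilon$. Outside the event that we stop at once, Gronwall's inequality bounds the mean square of $\sup|(\Gamma,m)-\Theta^0|$ up to this time by $C_L\varepsilon^2$. Let $n\to\infty$, then $\varepsilon\to0$, then $L\to\infty$. The lemma follows from \eqref{eq:close}.
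\end{proof}

We apply the lemma twice. Fix $u_0$, and let $0\le u\le u_0$ and $v\ge0$. Let $\tilde M_0$ and $\tilde H$ be the analogues of $M_0$ and $\hat H$ for the flow reversed from time $\tau$. With $U=U(0)$ we have $M_u(0)=U^*\tilde M_0(-u)U$. The lemma for the reversed flow on $[-u_0,-u]$ shows that $\Theta(M_u(0))-\Theta(\hat M)\to0$, where
\[
\hat M=U^*\bigl(\tilde M_0(-u_0)+\tilde H(-u)-\tilde H(-u_0)-(u_0-u)\tau\bigr)U .
\]
This matrix is measurable at time $\tau$. The lemma on $[0,v]$ then shows that $UM_u(v)U^*$ and
\begin{equation}\label{eq:sum}
\tilde M_0(-u_0)+\bigl(\tilde H(-u)-\tilde H(-u_0)\bigr)+U\bigl(\hat H(v)-\hat H(0)\bigr)U^*-(u_0-u+v)\tau
\end{equation}
have resolvents whose difference tends to $0$. These resolvents are normal, so their spectra are close in Hausdorff distance. The largest eigenvalues of the two Hermitian matrices are tight, and hence their difference tends to $0$ in probability.

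The first term of \eqref{eq:sum} has the spectrum of a centered GUE matrix. The next two terms are Hermitian Brownian motions, independent of it and of each other. So, jointly in $(u,v)$, the spectrum of \eqref{eq:sum} has the same law as that of $H(\tau+v)-H(u)-c(v-u)$ for a Hermitian Brownian motion $H$. Let $\operatorname{dist}$ be the Prokhorov distance between laws, for the topology of locally uniform convergence. By tightness we have proved
\begin{equation}\label{eq:small}
\operatorname{dist}(S_n^{\kappa_n},S_n^0)\to0\quad\text{whenever }\kappa_n\to0 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:family}}

By \eqref{eq:small} and a diagonal argument, $\limsup_n\operatorname{dist}(S_n^\kappa,S_n^0)\to0$ as $\kappa\downarrow0$. Since $S_n^\kappa$ converges for each $\kappa>0$, the laws of $S_n^0$ form a Cauchy sequence. Call the limit $\cS_0$. We now have $S_n^{\kappa_n}\to\cS_\kappa$ whenever $\kappa_n\to\kappa\in[0,\infty]$. Another diagonal argument shows that the law of $\cS_\kappa$ is continuous in $\kappa$. Parts (a) and (b) have been proved.

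Lemma \ref{lem:GUE} and Fatou's lemma give $\gamma(0)<\infty$. The function $\kappa/\sinh\kappa a$ is strictly decreasing in $\kappa$ for $a>0$, so $\gamma$ is strictly decreasing. Injectivity therefore follows from \eqref{eq:gamma}, which we now prove.

Take positive $\kappa_n\to\kappa$, let $u=2x$, and consider $a_1'(v)-a_1(v)$ on $[0,2]$. Since $\Psi_{M_0}$ is increasing, $\langle e_1',\Psi(M_0)e_1'\rangle\le\Psi_{M_0}(a_1)$. By \eqref{eq:aprime}, the drift of $a_1'-a_1$ is at least
\[
\sum_{l\ge2}\kappa_n\coth\kappa_nY_l'-\sum_{l\ge2}\kappa_n\coth\kappa_nY_l .
\]
This is bounded in $L^1$, by Lemma \ref{lem:pair}(b) and Lemma \ref{lem:GUE}(iv). The time integral of the drift has bounded mean, by Lemma \ref{lem:GUE}(i). Hence the finite variation part of $a_1'-a_1$ has bounded expected total variation. The martingale part has quadratic variation
\[
2\int_0^2\bigl(1-|\langle e_1,e_1'\rangle|^2\bigr)\,dv\le4.
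\]
These bounds give the condition P-UT of \cite[Ch.~VI, \S6]{JS}. Under that condition a limit in law is a semimartingale, and the quadratic variations converge in law as well \cite[Theorem VI.6.26]{JS}. By Lemma \ref{lem:pair}(b),
\begin{equation}\label{eq:QV}
\EE\,\mathcal V_x=\lim_{n\to\infty}2\int_0^2\EE\bigl(1-p(v)\bigr)\,dv,
\end{equation}
where $p(v)$ is the probability, given $A$, that the walk started at $1$ at time $v-u$ is at $1$ at time $v$. Considering paths with exactly one jump and paths with at least one jump, we get
\[
\sum_{l=2}^K\Bigl(\int_{v-u}^v\sigma_{1l}^2\Bigr)\exp\Bigl(-\int_{v-u}^v(r_1+r_l)\Bigr)\le1-p(v)\le\int_{v-u}^vr_1 .
\]

By Lemma \ref{lem:GUE}(i) and (ii), the tails of the sums defining $r_l$ are uniformly small in probability, also after integration in time, and $r_1$ is uniformly integrable. So $\EE r_1\to\gamma(\kappa)$ at each time. The upper bound then gives $\EE\,\mathcal V_x\le4u\gamma(\kappa)$, which settles the case $\kappa=\infty$. For $\kappa<\infty$, let $n\to\infty$ in the lower bound and use the stationarity of the gaps of $\cA$. Then let $u\downarrow0$, using Fatou's lemma, and finally let $K\to\infty$. This gives $\liminf\EE\,\mathcal V_x/(4u)\ge\gamma(\kappa)$. Since $4u=8x$, \eqref{eq:gamma} follows. \qed

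\subsection{Proof of Theorem \ref{thm:landscape}}

If $\kappa_n\not\to\infty$, then $\kappa_n\to\kappa<\infty$ along a subsequence. Along it, $L_n^{\kappa_n}(\cdot,0;\cdot,1)=S_n^{\kappa_n}$ converges to $\cS_\kappa$, which is not the Airy sheet.

Suppose that $\kappa=\kappa_n\to\infty$, and write $L_n=L_n^{\kappa_n}$. By Theorem \ref{thm:family} and Brownian scaling, each $L_n(\cdot,s;\cdot,t)$ converges in law to $\cL(\cdot,s;\cdot,t)$. Sheets over disjoint time intervals use disjoint blocks of $Z$, so they are independent. Fix finitely many times, and let $L$ be a joint subsequential limit. It remains to prove \eqref{eq:comp} for $L$.

Let $I=(ns,nt]$, $J=(nt,nt']$, $a=\tau s+2x$ and $b=\tau t'+2y$. By variation of constants, the $J\times I$ block of $G^{I\cup J}(a,b)$ is
\[
\zeta=\kappa\int_a^bG^J(w,b)\,dZ_{J\times I}(w)\,G^I(a,w).
\]
Given $Z^I$ and $Z^J$, this is a centered complex Gaussian matrix. The conditional mean of $\|\zeta\|_2^2$ is
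\[
\mu=4\kappa^2\int_a^b\|G^J(w,b)\|_2^2\,\|G^I(a,w)\|_2^2\,dw .
\]
If $\mu_j$ are the eigenvalues of its covariance, then the conditional mean of $e^{-\|\zeta\|_2^2/(\varepsilon\mu)}$ is $\prod_j(1+\mu_j/(\varepsilon\mu))^{-1}\le\varepsilon$. Hence $\PP(\|\zeta\|_2^2\le\varepsilon\mu)\le e\varepsilon$. Also
\[
\|\zeta\|_2^2\le\|G^{I\cup J}(a,b)\|^2\sum_le^{-2\kappa Y_l},
\]
where the $Y_l$ are formed from $\Lambda^{I\cup J}(a,b)$. This sum is tight by Lemma \ref{lem:GUE}(i). Restrict the integral for $\mu$ to $w=\tau t+2z$ with $|z|\le K$. The centering terms add up, and we obtain
\[
L_n(x,s;y,t')\ge\frac1{2\kappa}\log\int_{-K}^Ke^{2\kappa(L_n(x,s;z,t)+L_n(z,t;y,t'))}\,dz-o(1)
\]
in probability. Let $n\to\infty$, using locally uniform convergence, and then let $K\to\infty$. Almost surely,
\[
L(x,s;y,t')\ge\sup_z\bigl(L(x,s;z,t)+L(z,t;y,t')\bigr).
\]
The two sheets on the right are independent and have the same laws as those of $\cL$. By \eqref{eq:comp} for $\cL$, the two sides have the same law, so they are almost surely equal. By continuity, equality holds for all $x$ and $y$ at once. \qed

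\end{document}
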